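\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Almost Quarter-Pinched Intermediate Ricci Curvature]{Classification of Manifolds with Pointwise Almost Quarter-Pinched Intermediate Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed manifold carries a metric locally isometric to a compact rank one symmetric space if, at each point, its second intermediate Ricci curvature is almost quarter-pinched against its largest sectional curvature. The hypothesis allows negative sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to extend the Petersen--Tao classification of almost quarter-pinched manifolds \cite{PT} to a class of metrics that need not be positively curved. For a point $x$ of a Riemannian manifold, let $K_{\max}(x)$ be the largest sectional curvature at $x$, and let
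\[
\Ric_2(x)=\min\{K(X,Y)+K(X,Z): X,Y,Z\in T_xM\text{ orthonormal}\}.
\]
Our result is the following.

\begin{theorem}\label{main}
For each $n\geq 4$ there is $\varepsilon(n)>0$ such that every closed connected Riemannian $n$-manifold $M$ with
\begin{equation}\label{hyp}
\Ric_2(x)\geq \left(\tfrac12-\varepsilon\right)K_{\max}(x)>0\qquad\text{for all }x\in M
\end{equation}
admits a metric that is locally isometric to a round sphere or another compact rank one symmetric space (CROSS). In particular, $M$ is diffeomorphic to a CROSS if it is simply connected, and to a spherical space form if $n$ is odd.
\end{theorem}

Petersen and Tao proved this for simply connected manifolds with sectional curvatures in $[1/4-\varepsilon,1]$. They built on the work of Brendle and Schoen \cite{BS1}, \cite{BS2}, and sharpened the topological results of Berger \cite{Berger} and Abresch--Meyer \cite{AM}. Theorem \ref{main} weakens their hypotheses in three ways. The lower bound is imposed only on the mean of two sectional curvatures, curvatures at different points are never compared, and the fundamental group is arbitrary. As in \cite{PT}, the constant depends on $n$ and is not effective.

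The first change admits metrics far from quarter-pinched ones. For $-3<h<1$, the Berger metric on $S^{2m+1}$ with Sasakian structure $(\phi,\eta)$ and $\phi$-sectional curvature $h$ has
\[
K(X,Y)=\tfrac{h+3}{4}+\tfrac{1-h}{4}\left(\eta(X)^2+\eta(Y)^2-3\langle \phi X,Y\rangle^2\right).
\]
Thus $K_{\max}=1$ and $\Ric_2\geq(5h+3)/4$. When $h=-1/5$ it satisfies \eqref{hyp} with $\varepsilon=0$, while its sectional curvatures fill out $[-1/5,1]$. In dimension four one cannot go on to means of three sectional curvatures, since $S^2\times S^2$ has $K_{\max}=1$ and $\Ric=1>3/4$.

The closest earlier results with weakened pinching conditions stop at the threshold $1/4$. Andrews--Nguyen \cite{AN} and Ni--Wilking \cite{NW} treated quarter-pinched flag curvature, which forces $K\geq0$. Guijarro and Wilhelm \cite{GW} extended the topological sphere theorem to intermediate Ricci curvature. Li \cite{Li} found a four-frame condition that implies positive isotropic curvature and holds when $\Ric_2>K_{\max}/2$. Together with \cite{BT}, it shows that a closed simply connected manifold satisfying this strict inequality is diffeomorphic to a sphere.

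We follow the plan of \cite{PT}, which is to take a limit of the Ricci flows of a sequence of counterexamples. There are three obstacles. First, the complex sectional curvatures are not almost nonnegative. We show, by a polarization like those of Berger and \cite{NW}, that the weaker PIC1 condition of \cite{Brendle} almost holds. Second, no injectivity radius estimate is available. We therefore take limits on balls in tangent spaces, a familiar device also used in \cite{DLSST}. Third, and most seriously, there is no curvature bound, so the flows have no evident common lifespan. We prove that \eqref{hyp} forces a Morrey bound for the curvature at the scale of the diameter. The proof uses a divergence identity in the style of Obata \cite{Obata} and Gidas--Spruck \cite{GS}, and combines the Bochner and Bianchi identities as in the almost-Schur lemma of De Lellis and Topping \cite{DT}. For related rigidity results on noncompact pinched manifolds see \cite{DLSST}, \cite{RP}.

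Standard facts about holonomy are taken from \cite{Besse}, and those about Ricci flow from \cite{Book}.

\section{Proof of Theorem \protect\ref{main}}

We write $R$ for the curvature tensor, with $K(X,Y)=R(X,Y,X,Y)$ for orthonormal $X,Y$. The scalar curvature is $S$, and $I$ is the curvature tensor of the unit sphere. The letters $c,C$ denote positive constants that depend only on $n$. For $0\leq\delta\leq1/4$ consider the condition
\begin{equation}\tag{$P_\delta$}
\Ric_2\geq\left(\tfrac12-\delta\right)K_{\max}>0.
\end{equation}
It gives $|K|\leq K_{\max}$ and $\Ric\geq(n-1)K_{\max}/8$. Hence
\begin{equation}\label{comparable}
c|R|\leq K_{\max}\leq S,\qquad \Ric\geq cS.
\end{equation}
Define
\begin{align*}
\Phi(R)&=\max\{K(X,W)-2K(X,Y)-2K(X,Z)\},\\
\Psi(R)&=\min\{R_{1313}+R_{2323}+\mu^2(R_{1414}+R_{2424})-2\mu R_{1234}\},
\end{align*}
where both extrema run over orthonormal four-frames and $\mu\in[0,1]$. Then $(P_\delta)$ implies $\Phi\leq2\delta S$.

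The inequality $\Psi>0$ is the PIC1 condition, and $\Psi\geq0$ says that the product with a line has nonnegative isotropic curvature. Under Ricci flow, in evolving orthonormal frames, $\partial_tR=\Delta R+Q(R)$ with $Q$ quadratic. The convex cone $\{\Psi\geq0\}$ is preserved by the ODE $\dot R=Q(R)$, and a closed manifold with $\Psi>0$ is diffeomorphic to a spherical space form \cite{Brendle}.

We need three facts, which are proved in Sections \ref{algebra} and \ref{analysis}.

\begin{lemma}\label{pic}
If an algebraic curvature tensor has $\Phi\leq0$, then it has $\Psi\geq0$.
\end{lemma}

\begin{lemma}\label{hol}
There is $\delta_0(n)>0$ with the following property. If a connected Riemannian $n$-manifold, not necessarily complete, has $\Ric>0$, $\Phi\leq\delta_0S$, and restricted holonomy different from $SO(n)$, then $n$ is even and $K\geq cS$.
\end{lemma}

\begin{proposition}\label{morrey}
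There are $\delta_1(n)\in(0,1/4]$ and $\alpha(n)\in(0,1)$ such that a closed connected $n$-manifold of diameter $D$ satisfying $(P_{\delta_1})$ has
\[
\frac{r^2}{|B(x,r)|}\int_{B(x,r)}S\leq C\left(\frac rD\right)^{2\alpha}
\]
for all $x$ and all $0<r\leq D$. Here $|B|$ is the volume of $B$.
\end{proposition}

Suppose the theorem is false in dimension $n$. Then there are closed manifolds $(M_i,g_i)$ of diameter one that satisfy $(P_{\varepsilon_i})$ with $0<\varepsilon_i\to0$, none of which admits a metric locally isometric to a CROSS. Let $g_i(t)$ be their Ricci flows. We take $i$ large and pass to subsequences freely. Dropping the index, put
\[
k(t)=\max_M|R(t)|,\qquad A(t)=\int_0^tk(s)\,ds.
\]

We first claim that $g(t)$ satisfies $(P_{\delta(t)})$ with $\delta(t)=2\varepsilon+C_1A(t)$, as long as $\delta(t)\leq1/4$. Consider
\[
K(X,Y)+K(X,Z)-\left(\tfrac12-\delta(t)\right)K(U,W)
\]
as a function of an orthonormal triple $X,Y,Z$ and an orthonormal pair $U,W$ at the same point. It is positive at $t=0$. At a first zero we have $K(U,W)=K_{\max}$, which is positive because $S>0$ is preserved. There $|Q(R)|\leq CkK_{\max}$ by \eqref{comparable}. So $\partial_t-\Delta$ of the function is at least $(C_1-C)kK_{\max}$. For $C_1>C$ this contradicts the maximum principle, and the claim follows.

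Since $\dot k\leq Ck^2$ in the barrier sense, we can choose $\eta(n)\in(0,1/2]$ so that whenever $A(t)\leq\eta$ the following hold:
\begin{equation}\label{good}
(P_{\delta_1}),\qquad \Phi\leq\delta_0S,\qquad \tfrac12\leq\diam g(t)\leq1,\qquad k(t)\leq2k(s)\text{ for }s\leq t.
\end{equation}
The last of these gives $tk(t)\leq1$. Suppose $0<t\leq1$ and $A(t)\leq\eta$. Let $t_*$ maximize $s^{1-\alpha}k(s)$ on $[0,t]$ and set $k_*=k(t_*)$. Then $k\leq2k_*$ on $[t_*/2,t_*]$, so Shi's estimate gives $|\nabla R|\leq Ck_*/\sqrt{t_*}$ at time $t_*$. By \eqref{comparable}, at this time $S\geq ck_*$ on some ball of radius $c\sqrt{t_*}\leq1/2$. Proposition \ref{morrey} now yields $t_*k_*\leq Ct_*^\alpha$. Therefore
\[
k(s)\leq Cs^{\alpha-1}\quad(0<s\leq t),\qquad A(t)\leq Ct^\alpha.
\]
By continuity there is $\tau(n)>0$ such that all the flows exist on $[0,\tau]$ and satisfy $A(\tau)\leq\eta$ and $k(t)\leq Ct^{\alpha-1}$. In particular \eqref{good} holds on this interval.

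Next we bound $\Psi$ from below. At $t=0$ we have $\Phi(R+\frac23\varepsilon SI)\leq0$, so Lemma \ref{pic} gives $\Psi(R+\varepsilon SI)>0$. Put
\[
e(t)=\varepsilon\exp(C_2A(t)),\qquad \widetilde R=R+e(t)SI,
\]
and note that $e\leq1$ for large $i$. Suppose $\Psi(\widetilde R)$ reaches zero for the first time, and let $L$ be the linear functional in the definition of $\Psi$ at which the minimum is attained. Invariance of the cone gives $L(Q(\widetilde R))\geq0$. Also $|Q(R)-Q(\widetilde R)|\leq CekS$, $L(I)\geq2$, and $(\partial_t-\Delta)S\geq0$. Hence
\[
(\partial_t-\Delta)L(\widetilde R)\geq(2C_2-C)ekS,
\]
which is impossible when $C_2$ is large. Thus $\Psi(R)\geq-C\varepsilon S$ on $[0,\tau]$.

Now fix $t_0=\tau/2$. Given points $x_i\in M_i$, pull the flows back by the exponential map of $g_i(t_0)$ to the ball $B$ of radius $r_0(n)$ in $T_{x_i}M_i$, with $r_0$ small. By the curvature bound and Shi's estimates, a subsequence converges smoothly to a Ricci flow on $B\times(\tau/4,\tau)$; see \cite[Section 4]{Hamilton}. We call this a \emph{local limit}. It satisfies $\Psi\geq0$, $\Phi\leq\delta_0S$, and $\Ric\geq cS\geq0$.

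We use two strong maximum principles on a local limit. By the scalar one, if $S$ has a zero at time $t_0$, then it vanishes on all of $B$ at that time. The second is due to Brendle and Schoen (\cite{BS2}, \cite[Chapter 9]{Book}): for a Ricci flow with nonnegative isotropic curvature, at an interior time, the set of four-frames with zero isotropic curvature is invariant under parallel transport. Its proof applies Bony's principle in charts of the frame bundle, so it does not require completeness. We apply it on $B\times\mathbb R$ to the frames
\[
(e_1,0),\quad(e_2,0),\quad(e_3,0),\quad(\mu e_4,\sqrt{1-\mu^2}).
\]
It shows that, for fixed $\mu$, the frames on which the expression defining $\Psi$ vanishes at time $t_0$ are preserved by parallel transport. So $\Psi$, too, vanishes on all of $B$ at time $t_0$ if it vanishes at one point.

Let $h_i$ be either $S$ or $\Psi$ for the metric $g_i(t_0)$. If $h_i(x_i)\to0$, then applying the above to every subsequence shows that $h_i\to0$ uniformly on $B(x_i,r_0/2)$. The diameters are at most one, so a bounded number of repetitions gives
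\begin{equation}\label{spread}
h_i(x_i)\to0\quad\Longrightarrow\quad\max_{M_i}|h_i|\to0.
\end{equation}
For $h_i=S$ the conclusion of \eqref{spread} is impossible. Indeed, it would give $\max|R|\cdot\diam^2\to0$, so $M_i$ would be finitely covered by a nilmanifold by Gromov's theorem \cite{Gromov}. But $\pi_1(M_i)$ is finite since $\Ric>0$. Hence the scalar curvatures of $g_i(t_0)$ have a uniform positive lower bound, and all local limits have $\Ric>0$ at time $t_0$.

No $M_i$ is a spherical space form, so $\Psi\leq0$ somewhere on $(M_i,g_i(t_0))$. Our lower bound for $\Psi$ and \eqref{spread} then show that $\Psi\to0$ uniformly. Thus every local limit has $\Psi=0$ at time $t_0$. Its restricted holonomy at that time cannot be $SO(n)$, for otherwise averaging over the $SO(n)$-orbit of a null frame would give $(1+\mu^2)S=0$. By Lemma \ref{hol}, $n$ is even and the limit has $K\geq cS$. The base points were arbitrary, so the sectional curvatures of $g_i(t_0)$ have a uniform positive lower bound for large $i$.

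Klingenberg's even-dimensional estimate now bounds the injectivity radii of $g_i(t_0)$ from below. By Hamilton's compactness theorem \cite{Hamilton}, a subsequence of the flows converges to a flow on a closed manifold $M$ diffeomorphic to $M_i$. At time $t_0$ it has $K>0$ and, as before, restricted holonomy different from $SO(n)$. Berger's holonomy theorem leaves three possibilities for the universal cover: it is symmetric, it is quaternionic K\"ahler of dimension at least eight, or its holonomy is $U(n/2)$.

In the first case it is a CROSS. In the second it is isometric to quaternionic projective space, as it is compact and positively curved \cite[Theorem 14.43]{Besse}. In the third it is a compact K\"ahler manifold with positive bisectional curvature, and so is biholomorphic to $\mathbb{CP}^{n/2}$ by \cite{Mori}, \cite{SY}. The deck transformations preserve the complex structure up to sign. Their linear or antilinear lifts to $\mathbb C^{n/2+1}$ with real determinant $\pm1$ form a compact group. Averaging a Hermitian norm over this group produces a Fubini--Study metric that descends to $M$. In every case $M_i$ has a metric locally isometric to a CROSS. This contradiction proves Theorem \ref{main}.

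\section{Proofs of Lemmas \protect\ref{pic} and \protect\ref{hol}}\label{algebra}

Suppose $\Phi(R)\leq0$. For an orthonormal frame $X,Y,Z,W$, write $y,z,w$ for $K(X,Y)$, $K(X,Z)$, $K(X,W)$. Then
\[
9(y+z)=4(2y+2z-w)+(2w+2z-y)+(2w+2y-z)\geq0.
\]
So $\Ric_2\geq0$. If $S=0$, all these sums vanish and $R=0$. Thus $S>0$ unless $R=0$.

\begin{proof}[Proof of Lemma \ref{pic}]
Fix an orthonormal four-frame and set
\[
p=R_{1313}+R_{2323}\geq0,\qquad q=R_{1414}+R_{2424}\geq0,\qquad r=R_{1234}.
\]
It suffices to prove $r^2\leq pq$. By symmetry we may assume $p\leq q$.

Restrict $R$ to the span of the frame. Average it over the finite group generated by the rotation $e_1\mapsto e_2\mapsto-e_1$ and the sign changes of two basis vectors. This preserves $p,q,r$ and the convex condition $\Phi\leq0$. The averaged tensor has no components with exactly three distinct indices, and
\[
K_{13}=K_{23}=p/2,\qquad K_{14}=K_{24}=q/2,\qquad R_{1342}=R_{1423}=-r/2.
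\]
From $\Phi\leq0$ we get $K_{12}\leq p+q$ and $K_{34}\leq2p$. For $s^2+t^2=1$ take
\[
X=se_1+te_3,\quad Z=-te_1+se_3,\quad W=\frac{e_2+e_4}{\sqrt2},\quad Y=\frac{e_2-e_4}{\sqrt2}.
\]
Then $K(X,Z)=p/2$, $K(X,W)=m+\frac32str$, and $K(X,Y)=m-\frac32str$, where
\[
2m=s^2(K_{12}+q/2)+t^2(K_{34}+p/2).
\]
Applying $\Phi\leq0$ to this frame gives
\[
9str\leq2m+2p\leq\left(3p+\tfrac32q\right)s^2+\tfrac92p\,t^2.
\]
As this holds for all $s,t$, we conclude that $3r^2\leq p(2p+q)\leq3pq$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hol}]
Since $\Ric>0$, the restricted holonomy fixes no vector. By Berger's theorem \cite[10.92]{Besse}, which is local, the curvature tensor at each point is of one of these types:
\begin{enumerate}
\item a direct sum of curvature tensors on two orthogonal subspaces, each of dimension at least two;
\item a multiple of the curvature tensor of an irreducible symmetric space of nonconstant curvature;
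\item K\"ahler;
\item quaternionic K\"ahler, with $n\geq8$.
\end{enumerate}
The tensors of these types form a closed cone, because each dimension has only finitely many simply connected irreducible symmetric spaces up to scale. By compactness of the unit sphere in this cone, it is enough to show that a nonzero such tensor with $\Phi\leq0$ has $K>0$ and that $n$ is then even. Recall that $S>0$ for such a tensor.

In type (1), take $X,W$ in one summand and $Y,Z$ in the other. Then $K(X,W)\leq0$. This gives $S\leq0$, so the type does not occur.

In type (2), the tensor is Einstein. If the rank is at least two, a unit vector $X$ on a wall of a Weyl chamber has a Jacobi operator that vanishes on a two-plane orthogonal to $X$. Taking $Y,Z$ in this plane gives $\Ric(X,X)\leq0$, which is false. So the symmetric space is a complex, quaternionic, or Cayley projective space.

For type (3), let $J$ be the complex structure and $H(X)=K(X,JX)$. Restrict $R$ to a complex two-plane $V$, and let $\Ric_V$ and $S_V$ be the traces of the restriction. For a unitary basis $X,Y$ of $V$, the bisectional curvature
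\[
b=K(X,Y)+K(X,JY)=\Ric_V(X,X)-H(X)
\]
is symmetric in $X$ and $Y$. From $\Phi\leq0$ we get $H(X)\leq2b$, that is, $3H(X)\leq2\Ric_V(X,X)$. The means of $H$ and $\Ric_V$ over the unit sphere of $V$ are $S_V/6$ and $S_V/4$, so equality holds for every $X$. Hence $H(X)=2b=H(Y)$ and
\[
H(X)=\tfrac13\left(\Ric_V(X,X)+\Ric_V(Y,Y)\right)=S_V/6.
\]
Any two vectors lie in a complex two-plane, so $H$ is constant and $R$ is a positive multiple of the Fubini--Study tensor.

In type (4), write $R=\nu R_0+R'$, where $R_0$ is the tensor of $\mathbb{HP}^{n/4}$ and $R'$ is hyperk\"ahler \cite[Chapter 14]{Besse}. Fix one of the complex structures $J$. If $Y\perp\mathbb HX$, then the restrictions of $R_0$ and $R'$ to the complex span of $X$ and $Y$ are K\"ahler, so $H$ is constant on this span by the preceding paragraph. Fix a unit vector $X$. Every unit vector lies in the span of unit vectors $X'\in\mathbb HX$ and $Y\perp\mathbb HX$, and $H(X')=H(Y)=H(X)$. Thus $H$ is constant. The Ricci flat K\"ahler tensor $R'$ then has constant holomorphic sectional curvature, so it vanishes, and $\nu>0$.
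\end{proof}

\section{Proof of Proposition \protect\ref{morrey}}\label{analysis}

We begin by extracting what is needed about the Ricci tensor. Let $E$ be its trace-free part. We claim that there are $y\in(0,1)$, $w$, and $\delta_1>0$, depending only on $n$, such that $(P_{\delta_1})$ implies
\begin{equation}\label{ricci}
\Ric\geq\frac y4S,\qquad |E|^2\leq wS^2,\qquad w<w_0:=\frac{y(1-y)(n-2)^2}{n(n-1)}.
\end{equation}
It is enough to check this under $(P_0)$ with $y=2/(2n-3)$. We can then decrease $y$ and increase $w$ slightly, and obtain $\delta_1$ by compactness.

Assume $(P_0)$, normalize $K_{\max}=1$, and diagonalize $\Ric$. Averaging the bound for $\Ric_2$ gives $\Ric_{22}\geq(n-1)/4$ and
\[
\Ric_{11}-\Ric_{22}=\sum_{j\geq3}(K_{1j}-K_{2j})\leq\tfrac34(n-2).
\]
So the eigenvalues lie in $[\ell,\Lambda\ell]$, where $\ell$ is the least one and $\Lambda=(4n-7)/(n-1)$. It follows that $S\leq(4n-6)\ell$, which is the first inequality. Moreover
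\[
|\Ric|^2\leq(1+\Lambda)\ell S-n\Lambda\ell^2\leq\frac{(1+\Lambda)^2}{4n\Lambda}S^2,
\quad\text{so}\quad
|E|^2\leq\frac{9(n-2)^2}{4n(n-1)(4n-7)}S^2.
\]
The last coefficient is less than $w_0$ exactly when $9(2n-3)^2<8(2n-5)(4n-7)$, and this holds for $n\geq5$.

When $n=4$ we have $w_0=2/25$. The six coordinate planes form three orthogonal pairs. Let their curvatures be $m_j$ and $m_j+d_j$ with $d_j\geq0$, and set $\sigma=m_1+m_2+m_3$. Then $|E|^2=\sum d_j^2$ and $S=4\sigma+2\sum d_j$. Planes from different pairs share a basis vector, so $m_j+m_l\geq1/2$ for $j\neq l$. Hence $d_j\leq1-m_j\leq\sigma$ and $|E|^2\leq\sigma\sum d_j\leq S^2/32$. This proves \eqref{ricci}.

For $a>0$ define
\begin{equation}\label{lambda}
\lambda(a)=\max\left\{\int_M\left(aS\varphi^2-|\nabla\varphi|^2\right):\int_M\varphi^2=1\right\}>0.
\end{equation}
We shall find $N(n)>1$ and $a_0(n)>0$ such that
\begin{equation}\label{goal}
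a\lambda'(a)\leq N\lambda(a)\quad\text{for all }a>0,\qquad \lambda(a_0)\leq36D^{-2}.
\end{equation}
This implies the proposition. Indeed, for $r\leq D$ take $a=a_0(D/r)^{2/N}$, so that $\lambda(a)\leq36r^{-2}$. Test \eqref{lambda} with a cutoff that equals one on $B(x,r)$ and is supported in $B(x,2r)$. By volume doubling,
\[
a\int_{B(x,r)}S\leq Cr^{-2}|B(x,r)|,
\]
which is the assertion with $\alpha=1/N$.

Let $u>0$ be the maximizer in \eqref{lambda}, so that $\Delta u+aSu=\lambda u$. The eigenvalue is simple, hence smooth in $a$, and $\lambda'(a)=\int Su^2$. All constants below are independent of $a$. Put
\[
f=-\log u,\qquad m=|\nabla f|^2,\qquad V=aS-\lambda,\qquad p=2-\frac2{n-2},\qquad\rho=u^p.
\]
Then $\Delta f=m+V$, and the tensor
\[
T=\nabla^2f+\frac2{n-2}\,df\otimes df-\left(\frac m{n-2}+\frac Vn\right)g
\]
is trace-free. From $\dv\nabla^2f=\nabla\Delta f+\Ric(\nabla f)$ we get
\[
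\dv T=2T(\nabla f)+\left(\frac2n+\frac2{n-2}\right)V\nabla f+\frac{n-1}n\nabla V+\Ric(\nabla f).
\]
Consider the vector fields
\[
X_1=\rho\left(T(\nabla f)-\tfrac{n-1}nV\nabla f\right),\quad
X_2=\rho\left(\tfrac12S\nabla f-\Ric(\nabla f)\right),\quad
X_3=\rho\,m\nabla f.
\]
Using $\nabla\rho=-p\rho\nabla f$, and the contracted Bianchi identity for $X_2$, we find
\begin{align*}
\rho^{-1}\dv X_1&=|T|^2+\Ric(\nabla f,\nabla f)-\tfrac{n-1}nV^2+\tfrac{n-1}{n-2}Vm,\\
\rho^{-1}\dv X_2&=-\langle E,T\rangle+2\Ric(\nabla f,\nabla f)+\tfrac{n-2}{2n}SV-\tfrac12Sm,\\
\rho^{-1}\dv X_3&=2T(\nabla f,\nabla f)-m^2+\tfrac{n+2}nVm.
\end{align*}
Choose
\[
b=\frac{2(n-1)a}{(n-2)(1-y)}.
\]
Substituting $V=aS-\lambda$ and bounding the terms that contain $\lambda$, we obtain
\begin{align*}
\rho^{-1}\dv(X_1+bX_2)\geq{}&|T|^2-b\langle E,T\rangle+\tfrac14w_0b^2S^2\\
&+(1+2b)\Ric(\nabla f,\nabla f)-\tfrac12bySm\\
&-C\lambda(aS+m+\lambda).
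\end{align*}
By \eqref{ricci}, the first line on the right is at least $c(|T|^2+a^2S^2)$ and the second is nonnegative. Also
\[
-\rho^{-1}\dv X_3\geq\tfrac12m^2-C\left(|T|^2+a^2S^2+\lambda^2\right).
\]
Let $X=X_1+bX_2-c_1X_3$ with $c_1(n)>0$ small, and let $F=|T|+aS+m$. Young's inequality gives
\begin{equation}\label{div}
\dv X\geq\rho\left(cF^2-C\lambda^2\right),\qquad |X|\leq C\rho\,(F+\lambda)F^{1/2}.
\end{equation}

Now let $B$ be a ball of radius $r=\lambda^{-1/2}$. Let $0\leq\chi\leq1$ be a cutoff that equals one on $B$, is supported in $2B$, and has $|\nabla\chi|\leq C/r$. Multiply \eqref{div} by $\chi^4$ and integrate by parts. The term $\chi^3r^{-1}(F+\lambda)F^{1/2}$ is at most a small multiple of $\chi^4F^2$ plus $C\lambda^2$. Therefore
\begin{equation}\label{cacc}
\int\chi^4\left(a^2S^2+m^2\right)u^p\leq C\lambda^2\int_{2B}u^p\leq C\lambda^2|B|U^p,
\end{equation}
where $U^2=|B|^{-1}\int_{2B}u^2$.

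Since $\Ric\geq0$, the local Sobolev inequality of \cite{SC} holds: for $v$ supported in $2B$, with norms taken in the normalized measure of $2B$,
\[
\|v\|_{2n/(n-2)}\leq C\left(r\|\nabla v\|_2+\|v\|_2\right).
\]
Apply it to $|v|^{2(n-2)/(n-3)}$ and use H\"older's inequality to get
\[
\|v\|_{4n/(n-3)}\leq C\left(r\|\nabla v\|_4+\|v\|_4\right).
\]
With $v=\chi u^{p/4}$, this and \eqref{cacc} give
\[
\int_Bu^{2n/(n-2)}\leq C|B|U^{2n/(n-2)}.
\]
Note that $4-p=2(n-1)/(n-2)$. So for every measurable $\Omega\subset B$,
\begin{equation}\label{local}
\int_\Omega aSu^2\leq\left(\int_Ba^2S^2u^p\right)^{\frac12}\left(\int_\Omega u^{4-p}\right)^{\frac12}
\leq C\lambda\left(\frac{|\Omega|}{|B|}\right)^{\frac1{2n}}\int_{2B}u^2.
\end{equation}
Cover $M$ by balls of radius $r$ whose doubles have overlap at most $C$. Summing \eqref{local} with $\Omega=B$ gives $\int aSu^2\leq C\lambda$, which is the first inequality in \eqref{goal}.

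For the second, suppose that $\lambda(a)>36D^{-2}$, that is, $D>6r$. We show that $a$ cannot be small. For a ball $B$ of the cover let
\[
\Omega=B\cap\{aS\geq\lambda/2\}.
\]
On $\Omega$ we have $\Ric\geq c/(ar^2)$. Pick a point $o$ at distance $3r$ from the center of $B$. Along a minimal geodesic $\gamma$ from $o$ of length $l\in[2r,4r]$, the second variation formula gives
\[
\int_0^l\Ric(\dot\gamma,\dot\gamma)\sin^2(\pi t/l)\,dt\leq C/r.
\]
If $\gamma$ spends time $\theta$ in $\Omega$, the left side is at least $c\theta^3/(ar^4)$. Thus $\theta\leq Ca^{1/3}r$. By Bishop--Gromov comparison, the volume density in polar coordinates about $o$ at any $t\in[2r,l]$ is at most $4^{n-1}$ times its value at any $s\in[r,2r]$ on the same geodesic. Follow each geodesic up to its cut point or to distance $4r$, whichever comes first, and integrate over directions. This gives
\[
|\Omega|\leq Ca^{1/3}|B(o,2r)|\leq Ca^{1/3}|B|.
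\]
Summing \eqref{local} over the cover with these sets $\Omega$, we arrive at
\[
\lambda\leq\int_MaSu^2\leq\frac\lambda2+Ca^{1/(6n)}\lambda.
\]
This fails when $a=a_0(n)$ is small enough. Hence \eqref{goal} holds, and Proposition \ref{morrey} is proved.

\begin{thebibliography}{99}

\bibitem{AM} U. Abresch and W. T. Meyer, \emph{A sphere theorem with a pinching constant below $1/4$}. J. Differential Geom. 44 (1996), 214--261.

\bibitem{AN} B. Andrews and H. Nguyen, \emph{Four-manifolds with $1/4$-pinched flag curvatures}. Asian J. Math. 13 (2009), 251--270.

\bibitem{Berger} M. Berger, \emph{Sur les vari\'et\'es riemanniennes pinc\'ees juste au-dessous de $1/4$}. Ann. Inst. Fourier (Grenoble) 33 (1983), 135--150.

\bibitem{Besse} A. L. Besse, \emph{Einstein Manifolds}. Springer, Berlin, 1987.

\bibitem{Brendle} S. Brendle, \emph{A general convergence result for the Ricci flow in higher dimensions}. Duke Math. J. 145 (2008), 585--601.

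\bibitem{Book} S. Brendle, \emph{Ricci Flow and the Sphere Theorem}. Graduate Studies in Mathematics 111, AMS, Providence, RI, 2010.

\bibitem{BS1} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}. J. Amer. Math. Soc. 22 (2009), 287--307.

\bibitem{BS2} S. Brendle and R. Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}. Acta Math. 200 (2008), 1--13.

\bibitem{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}. arXiv:2610.02325.

\bibitem{DT} C. De Lellis and P. M. Topping, \emph{Almost-Schur lemma}. Calc. Var. Partial Differential Equations 43 (2012), 347--354.

\bibitem{DLSST} A. Deruelle, M.-C. Lee, F. Schulze, M. Simon, and P. M. Topping, \emph{PIC1 pinched manifolds are flat or compact}. arXiv:2603.22086.

\bibitem{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}. Comm. Pure Appl. Math. 34 (1981), 525--598.

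\bibitem{Gromov} M. Gromov, \emph{Almost flat manifolds}. J. Differential Geom. 13 (1978), 231--241.

\bibitem{GW} L. Guijarro and F. Wilhelm, \emph{A softer connectivity principle}. arXiv:1812.01021.

\bibitem{Hamilton} R. Hamilton, \emph{A compactness property for solutions of the Ricci flow}. Amer. J. Math. 117 (1995), 545--572.

\bibitem{Li} X. Li, \emph{Sectional curvature, isotropic curvature, and Yau's pinching problem}. arXiv:2508.21661.

\bibitem{Mori} S. Mori, \emph{Projective manifolds with ample tangent bundles}. Ann. of Math. (2) 110 (1979), 593--606.

\bibitem{NW} L. Ni and B. Wilking, \emph{Manifolds with $1/4$-pinched flag curvature}. Geom. Funct. Anal. 20 (2010), 571--591.

\bibitem{Obata} M. Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}. J. Differential Geom. 6 (1971), 247--258.

\bibitem{PT} P. Petersen and T. Tao, \emph{Classification of almost quarter-pinched manifolds}. Proc. Amer. Math. Soc. 137 (2009), 2437--2440.

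\bibitem{RP} \emph{Ricci pinching on Riemannian manifolds}. Preprint, arXiv:2612.24961.

\bibitem{SC} L. Saloff-Coste, \emph{Uniformly elliptic operators on Riemannian manifolds}. J. Differential Geom. 36 (1992), 417--450.

\bibitem{SY} Y.-T. Siu and S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}. Invent. Math. 59 (1980), 189--204.

\end{thebibliography}
\end{document}
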